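\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{Huygens' principle from Weyl gauge fields: a counterexample and a global rigidity theorem for Hadamard's problem in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hadamard's problem asks which wave operators propagate signals only along light rays. In four dimensions the known examples with real coefficients are the conformal wave operators of flat space and of plane waves, and Carminati and McLenaghan conjectured that there are no others. We disprove this conjecture. The conformal wave operator on a product of surfaces of curvatures $K$ and $-K/4$, coupled to a Weyl gauge field of strength $K/4$, satisfies Huygens' principle. We show that it is the only non-trivial real example on any spacetime conformal to a product of surfaces, in particular on any spherically symmetric one. We then turn to the global problem. On an analytic globally hyperbolic spacetime, Huygens' principle forces a light cone with a conjugate point to refocus entirely. It follows that Hadamard's original conjecture holds if, in addition, the spacetime is null complete, satisfies the null energy condition and has non-compact Cauchy surfaces.
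\end{abstract}

\tableofcontents

\section{Introduction}

Local scale symmetry entered physics with Weyl's gauge potential for lengths \cite{Weyl} and Bach's conformally invariant field equations \cite{Bach}. Both belong to conformal Cartan geometry. There the Bach tensor is the Yang--Mills current of the normal connection \cite{KL}, and conformally covariant operators are produced by tractor calculus \cite{BEG}. Attard and Fran\c{c}ois \cite{AF} showed how this calculus arises from a gauge theory by reduction of its symmetry. The present paper concerns the simplest operator of the calculus, the conformal wave operator coupled to a Weyl potential, and the oldest question about it.

In 1923 Hadamard \cite{Hadamard} asked for all second order hyperbolic operators which satisfy \emph{Huygens' principle}, that is, whose fundamental solutions are supported on light cones. The question is conformally invariant. The guess that every such operator is the flat wave operator in disguise became known as Hadamard's conjecture. In four dimensions Mathisson proved it for operators with flat principal part \cite{Mathisson}. Stellmacher disproved it in dimension six \cite{Stellmacher}. In 1965 G\"unther disproved it in dimension four, by showing that the wave operator of a plane wave is a Huygens operator \cite{Gunther65}.

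Later work suggested that G\"unther's examples are the only ones. McLenaghan proved this for conformally Ricci-flat metrics \cite{McL69}. Carminati and McLenaghan \cite{CM} then conjectured that \emph{every Huygens operator in four dimensions is equivalent to the wave operator of flat space or of a plane wave}, and began a verification by Petrov type. The conjecture is known in types N \cite{CM,MW} and III \cite{AMS}, and in type D for self-adjoint operators; see the review \cite{CzM}. These proofs use the first few of an infinite sequence of necessary conditions.
\medskip

We show that the conjecture is false. The equation
\begin{equation}\label{example}
t^2(\phi_{tt}-\phi_{xx})-\tfrac12\,t\,\phi_x-\tfrac14\,z^2(\phi_{yy}+\phi_{zz})+\tfrac{3}{16}\,\phi=0,\qquad t,z>0,
\end{equation}
satisfies Huygens' principle, and its metric has Petrov type D (Theorem \ref{thm:exist}). There is also a Hermitian version, which describes a charged scalar in a constant magnetic field. These operators are the only non-trivial real or Hermitian ones on spacetimes conformal to a product of surfaces (Theorem \ref{thm:unique}).

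We also prove that Hadamard's original conjecture is true under standard global hypotheses (Corollary \ref{cor:global}). The method is to follow the fundamental solution into a caustic, and not to expand it at its source. Huygens' principle excludes fold caustics, and on the remaining focal curves it forces the amplitude to change sign around a circle of rays. In a globally hyperbolic spacetime this is impossible (Theorem \ref{thm:focus}).

Both parts have precursors. In unpublished work, checked in Chu's thesis \cite{Chu}, McLenaghan found that a non-self-adjoint operator on a symmetric spacetime of type D passes the necessary conditions then available. This was put forward as a possible counterexample. We understand it to be the operator studied here, and the candidate should be credited to him. As far as we know, it had not been shown to satisfy Huygens' principle. Half-angle amplitudes around a focal curve appear in Friedlander's progressive waves in flat space \cite{Friedlander47}. Our treatment of double conjugate points follows Warner's Riemannian argument \cite{Warner}.
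\medskip

The paper is organized as follows. Section \ref{sec:geom} fixes notation and recalls the classical results we use. Section \ref{sec:prod} constructs the new operators and proves their uniqueness. Section \ref{sec:caustics} treats caustics and the global problem. Section \ref{sec:concl} gathers the results and says what remains open.

\section{The geometry of conformal wave operators}\label{sec:geom}

\subsection{Wave operators and their gauge symmetries}

Let $(M,g)$ be a time-oriented Lorentzian $4$-manifold of signature $(-,+,+,+)$, with scalar curvature $R$. A scalar operator with principal part $g^{ab}\partial_a\partial_b$ can be written uniquely as
\[
P=g^{ab}(\nabla_a+A_a)(\nabla_b+A_b)+c .
\]
We set $H=dA$. We call $P$ \emph{real} if $A$ and $c$ are real, and \emph{Hermitian} if $iA$ and $c$ are real. In the first case $A$ is a Weyl potential, that is, a connection on a real line bundle. In the second it is an electromagnetic potential.

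Two operators are \emph{equivalent} if they are related by diffeomorphisms, Weyl rescalings and gauge transformations:
\[
P\mapsto \Omega^{-3}P\,\Omega\quad (g\mapsto\Omega^2g),\qquad\qquad P\mapsto e^{-\chi}Pe^{\chi}\quad(A\mapsto A+d\chi).
\]
The conformal class of $g$, the form $H$ and the condition $c=-R/6$ are preserved. An operator is \emph{trivial} if it is locally equivalent to the flat wave operator. This holds when the Weyl tensor vanishes, $H=0$ and $c=-R/6$.

\subsection{Hadamard's criterion}

In a convex neighbourhood let $\Gamma(x,y)$ be the signed squared geodesic distance. Hadamard's amplitude $U(x,y)$ is the smooth solution of
\[
2\nabla\Gamma\cdot(\nabla+A)U+(\Box\Gamma-8)U=0,\qquad U(y,y)=1,
\]
with derivatives taken in $x$. It is the square root of the van Vleck determinant times $\exp(-\int_y^xA)$. We call
\[
V(x,y):=\frac{P_xU(x,y)}{U(x,y)}
\]
the \emph{tail function}. It is gauge invariant.

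The local retarded and advanced fundamental solutions are a multiple of $U\delta(\Gamma)$ on a half cone, plus a smooth tail inside it. The operator is a \emph{Huygens operator} if the tails vanish. We use two classical results \cite{Hadamard,Friedlander,GuntherBook,McL74}.
\begin{itemize}
\item[(H)] $P$ is a Huygens operator if and only if $V(x,y)=0$ whenever $\Gamma(x,y)=0$. This property is invariant under equivalence.
\item[(N)] A Huygens operator satisfies
\[
c=-R/6,\qquad \nabla^aH_{ab}=0,\qquad B_{ab}=c_0\,T_{ab}.
\]
Here $B_{ab}=(\nabla^c\nabla^d+\frac12R^{cd})W_{acbd}$ is the Bach tensor, $T_{ab}=H_{ac}H_b{}^c-\frac14g_{ab}H_{cd}H^{cd}$, and $c_0\neq0$ is a universal real constant.
\end{itemize}
The Taylor coefficients of $V$ at $x=y$ are universal polynomials in $g^{-1}$ and the derivatives of $g$, $A$ and $c$.

\subsection{Geometrical optics}

Let $\varphi$ satisfy $\nabla\varphi\cdot\nabla\varphi=0$ and $d\varphi\ne0$. Let $a\neq0$ satisfy the transport equation
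\begin{equation}\label{transport}
2\nabla\varphi\cdot(\nabla+A)a+(\Box\varphi)a=0 .
\end{equation}
Direct calculation gives
\begin{equation}\label{wkb}
P\big(a\,\delta(\varphi)\big)=(Pa)\,\delta(\varphi),\qquad
P\Big(e^{i\lambda\varphi}a\big(1+\tfrac{i\varepsilon}{\lambda}\big)\Big)=e^{i\lambda\varphi}\big(Pa-2a\nabla\varphi\cdot\nabla\varepsilon+O(\lambda^{-1})\big)
\end{equation}
for any function $\varepsilon$.

We also need the first correction in the stationary phase formula \cite[Theorem 7.7.5]{Hormander}. A non-degenerate critical point of $f$ contributes to $\int e^{i\lambda f}u\,dq$ a constant multiple of
\[
\lambda^{-1/2}|f''|^{-1/2}e^{i\lambda f}u\,\big(1+iL/\lambda+O(\lambda^{-2})\big),
\]
where
\begin{equation}\label{L}
L=\frac{u''}{2uf''}-\frac{u'f'''}{2u(f'')^2}-\frac{f''''}{8(f'')^2}+\frac{5(f''')^2}{24(f'')^3}.
\end{equation}
This expansion can be differentiated with respect to parameters.

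\section{New Huygens operators from products of surfaces}\label{sec:prod}

Let $N_1$ be a Lorentzian surface and $N_2$ a Riemannian surface, with Gauss curvatures $K_1$ and $K_2$. On $N_1\times N_2$ take $c=-R/6=-(K_1+K_2)/3$, and a potential $A=A_1+A_2$ with
\begin{equation}\label{field}
H=b_1\vol_1+b_2\vol_2,\qquad b_1,b_2\ \text{constant}.
\end{equation}
Then $P=P_1+P_2$, where $P_j=(\nabla+A_j)^2-K_j/3$. Geodesics of the product are pairs of geodesics, so $\Gamma=\Gamma_1+\Gamma_2$ and $U=U_1U_2$, where $U_j$ is the amplitude of the surface $N_j$. Therefore
\begin{equation}\label{sum}
V=V_1+V_2,\qquad V_j:=P_jU_j/U_j .
\end{equation}

\subsection{The tail function of a surface}

Consider a Riemannian surface of curvature $K$, with constant field $\beta\,\vol$. In polar coordinates about $y$ the metric is $dr^2+G^2d\theta^2$. Put
\[
\ell=\log(G/r),\qquad E=\int_0^rG\,dr,
\]
and choose the gauge $A=\beta E\,d\theta$. Then the amplitude is $e^{-\ell/2}$. With primes denoting $r$-derivatives, the Jacobi equation reads
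\begin{equation}\label{riccati}
\ell''+2\ell'/r+\ell'^2=-K .
\end{equation}
Applying $(\nabla+A)^2-K/3$ to $e^{-\ell/2}$ gives the tail function
\begin{equation}\label{Vsurf}
-\frac{\ell''}{6}+\frac{\ell'}{6r}+\frac{\ell'^2}{12}
+\frac{1}{G^2}\Big(-\frac12\ell_{\theta\theta}+\frac34\ell_\theta^2+\beta(E_\theta-2E\ell_\theta)+\beta^2E^2\Big).
\end{equation}

The same formula covers timelike separations on $N_1$. There the metric is $-dr^2+G^2d\eta^2$, with $r$ the proper time, and its negative is $dr^2+G^2d\theta^2$ with $\theta=i\eta$. So $V_1$ is \emph{minus} the expression \eqref{Vsurf}, with $K=-K_1$ and $\beta^2=-b_1^2$.

If $K$ is constant, then $G=\sin(\sqrt K r)/\sqrt K$, and \eqref{Vsurf} becomes
\begin{equation}\label{v}
v_{K,\beta^2}(r)=-\frac{K}{12}+\frac14\Big(\frac{K}{\sin^2(\sqrt K r)}-\frac1{r^2}\Big)+\frac{\beta^2}{K}\tan^2\frac{\sqrt K r}{2}.
\end{equation}
For $K=0$ this is $\beta^2r^2/4$.

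\begin{prop}\label{prop:dup}
For $K\neq0$ one has $v_{K,-K^2/16}=v_{K/4,\,0}$. There is no other coincidence between the functions $v_{K,\beta^2}$ with $K$ and $\beta^2$ real.
\end{prop}

\begin{proof}
Put $\alpha=\sqrt K r/2$. Since $4/\sin^22\alpha=1/\sin^2\alpha+1/\cos^2\alpha$, we have
\[
v_{K,\beta^2}=-\frac K{12}-\frac{\beta^2}{K}-\frac1{4r^2}+\frac{K}{16\sin^2\alpha}+\Big(\frac K{16}+\frac{\beta^2}{K}\Big)\frac1{\cos^2\alpha}.
\]
For $\beta^2=-K^2/16$ the last term vanishes. What remains is
\[
-\frac{K}{48}+\frac14\Big(\frac{K/4}{\sin^2\alpha}-\frac1{r^2}\Big)=v_{K/4,\,0}.
\]

Suppose now that $K\ne0$ and $\beta^2\neq-K^2/16$. The poles of $v_{K,\beta^2}$ nearest to the origin are at $r_0^2=\pi^2/K$. The coefficient of $(r-r_0)^{-2}$ there is $\frac14+4\beta^2/K^2$. So the function determines $K$ and $\beta^2$ among such pairs. For $K=0$ the function is entire, and it determines $\beta^2$.
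\end{proof}

\subsection{The exceptional operators}

\begin{thm}\label{thm:exist}
Let $K\neq0$ be real. The operator $P=(\nabla+A)^2-R/6$ on $N_1\times N_2$, with field \eqref{field}, satisfies Huygens' principle in each of the following cases:
\begin{enumerate}
\item[(a)] $K_1=K$, $\ K_2=-K/4$, $\ b_1=\pm K/4$, $\ b_2=0$. Here $P$ is real.
\item[(b)] $K_1=-K/4$, $\ K_2=K$, $\ b_1=0$, $\ b_2=\pm iK/4$. Here $P$ is Hermitian.
\end{enumerate}
On no open set is $P$ equivalent to the wave operator of flat space or of a plane wave.
\end{thm}

\begin{proof}
Consider a null separated pair of points whose proper time in $N_1$ and distance in $N_2$ both equal $r>0$. By \eqref{sum} and \eqref{v},
\begin{equation}\label{match}
V=-v_{-K_1,-b_1^2}(r)+v_{K_2,\,b_2^2}(r).
\end{equation}
This vanishes in both cases, by Proposition \ref{prop:dup}. Such pairs are dense among null separated pairs, so (H) applies.

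The Weyl tensor of a product of surfaces is $K_1+K_2$ times a non-zero parallel tensor of type D. Here $K_1+K_2=3K/4\neq0$, whereas a plane wave has type N or is conformally flat. Moreover $H\neq0$.
\end{proof}

\noindent\textbf{NB}: Equation \eqref{example} is case (a) with $K=1$. Indeed, for
\[
g=\frac{-dt^2+dx^2}{t^2}+4\,\frac{dy^2+dz^2}{z^2},\qquad A=\frac{dx}{4t},\qquad c=-\frac14,
\]
its left hand side is $-P\phi$.

\subsection{Uniqueness on products of surfaces}

We first show that the curvatures have to be constant.

\begin{prop}\label{prop:const}
Consider a connected surface with constant field. Suppose its tail function depends only on the distance between the two points, or in the Lorentzian case only on their proper time separation. Then its curvature is constant.
\end{prop}

\begin{proof}
Write the Taylor series $K=\sum\kappa_jr^j$ and $\ell=\sum_{j\geq2}\ell_jr^j$ at $y$. From \eqref{riccati},
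\[
\ell_2=-\frac{\kappa_0}{6},\quad \ell_3=-\frac{\kappa_1}{12},\quad \ell_4=-\frac{\kappa_2}{20}-\frac{\kappa_0^2}{180},\quad 42\,\ell_6=-\kappa_4-9\ell_3^2-16\ell_2\ell_4 .
\]
The coefficient of $r^2$ in \eqref{Vsurf} is
\[
-\tfrac43\ell_4-\tfrac12\partial_\theta^2\ell_4+\tfrac13\ell_2^2+\tfrac14\beta^2 .
\]
The function $\ell_4$ contains only the harmonics $0$ and $2$ in $\theta$, and the second is multiplied here by $2/3$. So that harmonic vanishes, which means $\nabla\nabla K=\psi g$ for a function $\psi$. The coefficient then equals $\psi/30+K^2/60+\beta^2/4$. It does not depend on $y$, so $\psi=C-K^2/2$ with $C$ constant.

Along unit speed geodesics we thus have $K''=C-K^2/2$. Write $\equiv$ for equality up to terms independent of $\theta$. Then
\[
\kappa_4\equiv-\frac{\kappa_1^2}{24},\qquad \ell_6\equiv-\frac{\kappa_1^2}{2016}.
\]
Since $\ell_3$ is a first harmonic, $\partial_\theta^2\ell_3=-\ell_3$ and $(\partial_\theta\ell_3)^2\equiv-\ell_3^2$. Also $\partial_\theta^2\ell_6\equiv-4\ell_6$.

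The terms of \eqref{Vsurf} containing $\beta$ contribute to the coefficient of $r^4$ only multiples of $\partial_\theta\ell_4=0$ and of $\kappa_0$. That coefficient is therefore
\[
\equiv-4\ell_6+\tfrac34\ell_3^2-\tfrac12\partial_\theta^2\ell_6+\ell_3\,\partial_\theta^2\ell_3+\tfrac34(\partial_\theta\ell_3)^2
\ \equiv\ -2\ell_6-\ell_3^2\ \equiv\ -\frac{\kappa_1^2}{168}.
\]
Hence $\kappa_1^2$ does not depend on the direction. In other words $dK\otimes dK$ is a multiple of the metric. Comparing ranks gives $dK=0$.

The Lorentzian case is the same calculation with $\theta=i\eta$.
\end{proof}

In the next statement no symmetry or splitting is assumed for $A$ or $c$.

\begin{thm}\label{thm:unique}
Let $P$ be a real or Hermitian Huygens operator with smooth coefficients, on a spacetime locally conformal to a product of surfaces. Then near each point $P$ is trivial or equivalent to one of the operators of Theorem \ref{thm:exist}.
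\end{thm}

\begin{proof}
We may work on a small product $N_1\times N_2$, with $c=-R/6$ by (N).

\emph{Step 1: diagonal fields.} Suppose $H=b_1\vol_1+b_2\vol_2$ for some functions $b_1,b_2$. The equations $dH=0$ and $\nabla^aH_{ab}=0$ make them constant. After a gauge transformation, \eqref{sum} holds.

By (H), $V_1(x_1,y_1)=-V_2(x_2,y_2)$ whenever the proper time between $x_1,y_1$ equals the distance between $x_2,y_2$. The two pairs can be moved independently. So Proposition \ref{prop:const} applies to both factors, and $K_1$ and $K_2$ are constant.

Now \eqref{match} must vanish. By Proposition \ref{prop:dup}, either we are in a case of Theorem \ref{thm:exist}, or $K_2=-K_1$ and $b_2^2=-b_1^2$. The numbers $b_1,b_2$ are both real or both imaginary, so in the last case they vanish. The metric is then conformally flat and $P$ is trivial.

\emph{Step 2: the mixed part of the field.} It remains to show that $H$ is diagonal. In this step we replace $H$ by $H/i$ in the Hermitian case, which only changes the sign of $c_0$.

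The Weyl tensor is $K_1+K_2$ times a parallel tensor. The formula for $B$ in (N) then shows that $B$ has no mixed components. It also shows that the trace-free part of its $N_j$-block is a non-zero constant multiple of the trace-free Hessian of $K_j$.

Write $H=b_1\vol_1+b_2\vol_2+H'$, with $H'$ mixed. The mixed part of $T$ is the image of $H'$ under a linear map with eigenvalues $\pm b_1\pm ib_2$. So $b_1=b_2=0$ on the open set where $H'\ne0$. Assume that this set is not empty.

In null coordinates $u,w$ on $N_1$ write $H=du\wedge\sigma+dw\wedge\sigma'$, where $\sigma,\sigma'$ are $1$-forms along $N_2$. Shrinking the set, we may assume $\sigma\neq0$. The Maxwell equations say that $\sigma$ and $\sigma'$ are closed and coclosed on $N_2$, and that $\partial_w\sigma=\partial_u\sigma'=0$.

Since $c_0T_{uu}=B_{uu}$, the function $T_{uu}=|\sigma|^2$ is constant on $N_2$. Thus $\sigma$ is the real part of a holomorphic $1$-form of constant non-zero length. Hence $N_2$ is flat and $\sigma=\sigma(u)$ is parallel.

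The trace-free part of the $N_2$-block of $T$ must now vanish. It is a non-zero multiple of the trace-free symmetric product of $\sigma$ and $\sigma'$, so $\sigma'=0$. Consequently the Hessian of $K_1$ vanishes on $(\partial_w,\partial_w)$ but not on $(\partial_u,\partial_u)$.

\emph{Step 3: a scaling limit.} Replace $w$ by an affine parameter $s$ on the curves $u=\text{const}$, normalized by $\partial_s=\nabla u$. With Euclidean coordinates $z$ on $N_2$ we get, after a gauge transformation,
\[
g=2\,du\,ds+m(u,s)\,du^2+dz^2,\qquad A=-(\sigma(u)\cdot z)\,du,\qquad K_1=\tfrac12\partial_s^2m .
\]
In the Hermitian case $A$ is multiplied by $i$. By Step 2, $\partial_s^2K_1=0$ and $K_1$ is not constant. So $m=\sum_{j\le3}m_j(u)s^j$.

The Taylor coefficients of $V$ along null directions are then polynomial in $s$. They vanish for all real $s$, and their vanishing passes to limits of equivalent operators. There are two cases.
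\begin{itemize}
\item Suppose $m_3(u_0)\neq0$ for some $u_0$. Put $u=u_0+\epsilon^2u'$, $s=s'/\epsilon$, $z=\epsilon^{1/2}z'$. As $\epsilon\to0$, the metric $g/\epsilon$ tends to $2\,du'ds'+m_3(u_0)s'^3du'^2+dz'^2$, and $A\to0$.
\item Suppose $m_3=0$. Choose $u_0$ with $m_2(u_0)\neq0$, and put $u=u_0+\epsilon u'$, $s=s'/\epsilon$. Then $g$ tends to $2\,du'ds'+m_2(u_0)s'^2du'^2+dz^2$, and $A\to0$.
\end{itemize}
In both cases the limit operator is analytic, so it is a Huygens operator by (H). It has $H=0$, $K_2=0$ and $K_1\not\equiv0$. This contradicts Step 1.
\end{proof}

Away from its centre, a spherically symmetric spacetime is conformal to a product $N_1\times S^2$. So Theorem \ref{thm:unique} solves Hadamard's problem on all such spacetimes. The only non-trivial solutions live on $AdS_2\times S^2$, with one radius twice the other.

\section{Huygens' principle at caustics: the global problem}\label{sec:caustics}

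In this section $M$ and $P$ are real-analytic, and $P$ is a Huygens operator. The coefficients $A$ and $c$ may be complex. A \emph{ray} is a future directed null geodesic.

\subsection{The wave of a point near a conjugate point}

Let $\gamma$ be a ray from $y$, with affine parameter $s$. Let $J$ be the $2\times2$ matrix of Jacobi fields in a parallel orthonormal frame of $\dot\gamma^\perp/\dot\gamma$, with $J=0$ and $\dot J=1$ at $y$. Conjugate points are the zeros of $\det J$. We call them \emph{simple} or \emph{double} according to the corank of $J$.

Before the first conjugate points, the light cone of $y$ is an immersed analytic hypersurface. Each local sheet carries the distribution
\begin{equation}\label{D}
D_y=e^{-\int_\gamma A}\,|\det J|^{-1/2}\,\delta(\varphi),
\end{equation}
where $\varphi$ is a defining function with $\nabla\varphi=\dot\gamma$ on the cone. This does not depend on the scale of $s$, and near $y$ it equals $2U\delta(\Gamma)$. So $PD_y=0$ near $y$. By analytic continuation, $PD_y=0$ up to the first conjugate points.

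Let $x_0$ be a conjugate point on $\gamma$. We describe the nearby rays from $y$ by a generating function. There is a function $\Phi(x,q)$, defined for $x$ near $x_0$ and $q$ near $0\in\RR^2$, with the following properties. Subscripts denote $q$-derivatives.
\begin{itemize}
\item For each $q$, the gradient $\nabla\Phi$ is null and future directed.
\item The covectors $d\Phi,d\Phi_1,d\Phi_2$ are independent.
\item The rays from $y$ near $\gamma$ are the curves $\Phi=\Phi_1=\Phi_2=0$, labelled by $q$.
\end{itemize}
To construct it, take a spacelike slice through $x_0$, with coordinates in which $\dot\gamma^\flat$ restricts to $dx^3$ at $x_0$. Solve the eikonal equation with initial values
\[
S=x^3+q_1x^1+q_2x^2+Q(x^1,x^2),
\]
where $Q$ is a quadratic form. Then $(q,S,S_1,S_2)$ are Darboux coordinates on the contact manifold of rays. The rays from $y$ form a Legendrian surface. For generic $Q$ this surface is transverse to $\{q=\text{const}\}$, so it is the $1$-jet graph of a function $S^0(q)$. Put $\Phi=S-S^0$.

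Differentiating the eikonal equation in $q$ gives
\begin{equation}\label{monotone}
\nabla\Phi\cdot\nabla\Phi_i=0,\qquad \nabla\Phi\cdot\nabla\Phi_{ij}=-h_{ij},\qquad h_{ij}:=\nabla\Phi_i\cdot\nabla\Phi_j ,
\end{equation}
and $h$ is positive definite. The Jacobi field $\xi$ of a variation $\delta q$ satisfies $d\Phi_i(\xi)=-\Phi_{ij}\delta q_j$. So $J$ and the Hessian $(\Phi_{ij})$ agree up to invertible factors.

By \eqref{monotone} the Hessian decreases strictly along each ray. It follows that conjugate points persist under perturbation of the ray, and that first conjugate points vary continuously. It also follows that $\det J$ vanishes to order one at a simple conjugate point and to order two at a double one.

\subsection{Simple conjugate points lie on focal curves}

\begin{prop}\label{prop:focal}
Suppose the first conjugate point $x_0$ of $y$ along $\gamma$ is simple. Then the rays near $\gamma$ which join $y$ to $x_0$ form a one-parameter family. Their directions at $x_0$ fill an arc of a circle
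\[
k(\theta)=e_0+\cos\theta\,e_1+\sin\theta\,e_2,
\]
where $e_0,e_1,e_2$ are orthonormal and $e_0$ is timelike. Normalize these rays by $\dot\gamma=k(\theta)$ at $x_0$, and put
\begin{equation}\label{rho}
\rho(\theta)=e^{-\int_y^{x_0}A}\;\Big|\frac{d}{ds}\det J\Big|^{-1/2}_{x_0}.
\end{equation}
Then $\rho''+\frac14\rho=0$.
\end{prop}

\begin{proof}
After a linear change of $q$ we have $\Phi_{11}=\Phi_{12}=0$ and $\Phi_{22}\neq0$ at $(x_0,0)$. Solve $\Phi_2=0$ for $q_2$, and let $f(x,q_1)$ be the resulting value of $\Phi$. Primes denote $q_1$-derivatives. The rays from $y$ are given by $f=f'=0$, and their conjugate points by the further equation $f''=0$. By \eqref{monotone}, $f''$ has a simple zero along each ray.

\emph{Step 1: the correction $L$ stays bounded.} For each $q$, choose a non-vanishing solution $a(x,q)$ of \eqref{transport} with phase $\Phi$, and a solution $\varepsilon(x,q)$ of $2\nabla\Phi\cdot\nabla\varepsilon=Pa/a$. Both are smooth near $(x_0,0)$. Consider
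\[
I_\lambda(x)=\int e^{i\lambda\Phi}\,a\,(1+i\varepsilon/\lambda)\,dq_1\,dq_2 ,
\]
for $x$ near a point of a ray before its conjugate point, with a cut-off equal to $1$ near the critical point. By \eqref{wkb} and stationary phase, $PI_\lambda=O(\lambda^{-2})$.

Integrate first in $q_2$, where the critical point is uniformly non-degenerate. This leaves the phase $f$ and a constant multiple of the amplitude $\lambda^{-1/2}u\,(1+i\varepsilon_1/\lambda+\cdots)$. Here $u=a|\Phi_{22}|^{-1/2}$, and $u$ and $\varepsilon_1$ are smooth at $(x_0,0)$. Integrating in $q_1$ gives
\[
I_\lambda=\text{const}\cdot\lambda^{-1}e^{i\lambda\varphi}\,\tilde a\,\big(1+i(L+\varepsilon_1)/\lambda+O(\lambda^{-2})\big),\qquad \tilde a=u\,|f''|^{-1/2},
\]
where $\varphi(x)$ is the critical value of $f$ and $L$ is given by \eqref{L}.

Since $PI_\lambda=O(\lambda^{-2})$, the function $\tilde a$ satisfies \eqref{transport}, and \eqref{wkb} gives
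\[
2\nabla\varphi\cdot\nabla(L+\varepsilon_1)=P\tilde a/\tilde a .
\]
The cone is $\{\varphi=0\}$. On it, $\tilde a$ and the amplitude of $D_y$ satisfy the same transport equation. Multiplying $a$ by a function of $q$ at the outset, we arrange that $\tilde a\,\delta(\varphi)=D_y$. Then $P\tilde a=0$ on the cone, by \eqref{wkb}.

So $L+\varepsilon_1$ is constant along each ray from $y$. In particular $L$ stays bounded as the conjugate point is approached.

\emph{Step 2: there are no folds.} The last term of \eqref{L} is the only one which can have a triple pole. Hence $f'''=0$ on the set
\[
\mathcal C=\{(x,q_1):f=f'=f''=0\}.
\]
At $(x_0,0)$ we have $d_xf=d\Phi$, $d_xf'=d\Phi_1$ and $d_xf''(\nabla\Phi)=-h_{11}\ne0$. These three covectors are independent, so $\mathcal C$ is a smooth surface.

As $f'''=0$ on $\mathcal C$, the field $\partial/\partial q_1$ is tangent to it. So $\mathcal C$ is locally the product of a curve $C\subset M$ through $x_0$ and an interval. Thus $f(x,\cdot)=0$ for all $x\in C$. In particular the rays with $q_2=q_2(x_0,q_1)$ all pass through $x_0$, and no other nearby ray from $y$ does.

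Their covectors $d_xf(x_0,q_1)$ are null and annihilate the tangent vector $n$ of $C$. Their directions form an immersed curve, because $d_xf$ and $d_xf'$ are independent. Hence $n^\perp$ is a Lorentzian $3$-space, and the directions fill an arc of its circle of null directions.

\emph{Step 3: the amplitude.} Use the angle $\theta$ as the coordinate $q_1$, and divide $\Phi$ by a positive function of $q_1$, so that $\nabla f(x_0,\theta)=k(\theta)$. This preserves the properties of $\Phi$, so Step 1 applies to the new function.

Let $x(\tau)$ be the ray with $x(0)=x_0$ and $\dot x(0)=k(\theta_0)$. Since $f(x_0,\cdot)=0$,
\[
f(x(\tau),\theta)=\tau\big(\cos(\theta-\theta_0)-1\big)+O(\tau^2).
\]
At $\theta=\theta_0$ this gives
\[
f''=-\tau+O(\tau^2),\qquad f'''=O(\tau^2),\qquad f''''=\tau+O(\tau^2).
\]
By \eqref{L},
\[
L=-\frac1{2\tau}\Big(\frac{u''}{u}+\frac14\Big)(x_0,\theta_0)+O(1).
\]
Since $L$ is bounded, $u''+u/4=0$ at $x_0$. Finally, comparing $\tilde a=u|f''|^{-1/2}$ with \eqref{D} as $\tau\to0$ shows that $u(x_0,\theta)=\rho(\theta)$.
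\end{proof}

\noindent\textbf{NB}: This explains the field strength in Theorem \ref{thm:exist}(a). Take $K=-1$. Rays related by a boost of rapidity $\eta$ refocus at the antipode in $AdS_2$. With rapidity in place of angle, the condition on the amplitude reads $\rho''=\rho/4$. Two such rays enclose the area $2\eta$, so a field of strength $\pm1/4$ supplies exactly the factor $e^{\pm\eta/2}$.

\subsection{Globally hyperbolic spacetimes}

Every solution of $\rho''+\rho/4=0$ changes sign after a full turn, while \eqref{rho} is single valued and non-zero. Global hyperbolicity allows us to make the full turn.

\begin{thm}\label{thm:focus}
Let $P$ be an analytic Huygens operator on a connected, analytic, globally hyperbolic spacetime. Suppose that a ray from $y$ has a conjugate point, and let $x_0$ be the first one. Then $x_0$ is double, and it is the first conjugate point of every ray from $y$. Moreover the Cauchy surfaces are compact and have finite fundamental group.
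\end{thm}

\begin{proof}
\emph{Limits of rays.} Consider a sequence of rays from $y$ to $x_0$, on each of which $x_0$ is the first conjugate point. Suppose their tangent vectors at one of the two ends converge to a non-zero vector.

The set $J^+(y)\cap J^-(x_0)$ is compact, and by strong causality the limit geodesic leaves it. So the affine lengths of the segments are bounded, and a subsequence converges to a ray from $y$ to $x_0$. On this ray $\det J=0$ at $x_0$. There is no earlier conjugate point, since it would persist on nearby rays. So $x_0$ is again the first conjugate point.

\emph{The point $x_0$ is not simple.} Suppose it is, and take the circle $k(\theta)$ of Proposition \ref{prop:focal}. Let $\mathcal I\subset\RR$ be the maximal open interval containing the initial arc with the following property: for $\theta\in\mathcal I$, the geodesic with tangent $k(\theta)$ at $x_0$ comes from $y$, and $x_0$ is its first conjugate point and is simple.

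Proposition \ref{prop:focal} applies at each $\theta\in\mathcal I$. It yields the same circle, since three points determine a circle. So $\rho''+\rho/4=0$ on $\mathcal I$, and $\rho$ is bounded.

Suppose $\mathcal I$ has a finite endpoint, and take a limit ray there. The exponential factor in \eqref{rho} has a non-zero limit. As $\rho$ is bounded, $\frac{d}{ds}\det J\neq0$ at $x_0$ on the limit ray. So $x_0$ is simple on it, and Proposition \ref{prop:focal} extends $\mathcal I$ beyond the endpoint. Hence $\mathcal I=\RR$.

By causality a geodesic meets $y$ at most once. So \eqref{rho} is $2\pi$-periodic and nowhere zero. This contradicts $\rho(\theta+2\pi)=-\rho(\theta)$.

\emph{All rays refocus.} We have shown that all first conjugate points are double. So the rays from $y$ near the given one have double conjugate points $x(q)$. These depend smoothly on $q$, because $\Phi_{11}+\Phi_{22}$ has a simple zero along each ray.

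At $(x(q),q)$ the functions $\Phi$, $\Phi_i$ and $\Phi_{ij}$ all vanish. Differentiating $\Phi=\Phi_j=0$ shows that $\partial_ix$ is annihilated by $d\Phi$, $d\Phi_1$ and $d\Phi_2$. Hence $\partial_ix=\mu_i\nabla\Phi$ for some functions $\mu_i$. The symmetry of second covariant derivatives gives
\[
\mu_1\nabla\Phi_2-\mu_2\nabla\Phi_1\equiv0\pmod{\nabla\Phi}.
\]
So $\mu_1=\mu_2=0$, and $x(q)=x_0$.

The set of null directions at $y$ whose ray has $x_0$ as first conjugate point is therefore open. It is closed by the limit argument above. So it is the whole sphere.

\emph{Topology.} Beyond a conjugate point a ray lies in $I^+(y)$. Hence $\partial I^+(y)$ is contained in the union of the segments from $y$ to $x_0$, and it is compact. As in Penrose's singularity theorem \cite[\S8.2]{HE}, projection along a timelike vector field maps this boundary homeomorphically onto a Cauchy surface. So the Cauchy surfaces are compact. The same argument applies to the universal cover of $M$, so their fundamental group is finite.
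\end{proof}

\begin{cor}\label{cor:global}
Let $(M,g)$ be connected, analytic, globally hyperbolic and null geodesically complete, with $\Ric(k,k)\geq0$ for all null $k$. Assume that its Cauchy surfaces are non-compact or have infinite fundamental group. Then every real or Hermitian analytic Huygens operator with principal part $g$ is trivial.
\end{cor}

\begin{proof}
By Theorem \ref{thm:focus}, no null geodesic contains a pair of conjugate points. A complete null geodesic with $\Ric(\dot\gamma,\dot\gamma)\ge0$ contains such a pair unless the tidal operator $\xi\mapsto R(\xi,\dot\gamma)\dot\gamma$ vanishes identically on $\dot\gamma^\perp/\dot\gamma$ \cite[Proposition 4.4.5]{HE}. So this operator vanishes for every null vector.

Its trace-free part is the Weyl spinor evaluated on the corresponding null direction. Hence $W=0$, and so $B=0$. By (N) we get $c=-R/6$ and $T=0$. For a real or purely imaginary field, $T=0$ implies $H=0$. So $P$ is trivial.
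\end{proof}

\noindent\textbf{NB}: Neither global hyperbolicity nor the energy condition can be dropped. A non-flat vacuum plane wave with constant profile is analytic and complete, but it is not globally hyperbolic \cite{Penrose}. The spacetime $dS_2\times\mathbb H^2$ of Theorem \ref{thm:exist}(a) with $K>0$ satisfies every hypothesis except the energy condition.

\section{Conclusion}\label{sec:concl}

In four dimensions, a Weyl gauge field can cancel the tail produced by conformal curvature. This happens on a product of surfaces of curvatures $K$ and $-K/4$, with field strength $K/4$, and it disproves the Carminati--McLenaghan conjecture. Among real and Hermitian operators on spacetimes conformal to products of surfaces, this example and its magnetic counterpart are the only non-trivial ones.

The analysis at caustics gives a condition of a different kind from the classical local ones. A Huygens wave can focus only along curves or at points, and around a focal curve its amplitude behaves as a spinor. In analytic globally hyperbolic spacetimes this rules out simple first conjugate points. Hadamard's conjecture then follows under the hypotheses of Corollary \ref{cor:global}.

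These results do not complete the local classification. In particular, we have not decided whether a counterexample with $H=0$ exists. It would have to be of Petrov type I or II. The global statement also leaves open the case of compact Cauchy surfaces with finite fundamental group, where light cones may refocus entirely.

\end{document}
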